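\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{An $\ell^2$-invisible group of type $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finite nonpositively curved cube complex of dimension three such that the Laplacian on the square-summable cochains of its universal cover is invertible in every degree. Its fundamental group is an $\ell^2$-invisible group of type $F$. This answers a question of L\"uck and shows that the zero-in-the-spectrum conjecture fails for finite aspherical complexes. Dimension three is optimal: we prove Lott's conjecture that zero lies in the spectrum of the universal cover of every finite $2$-complex.
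\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is \emph{$\ell^2$-invisible} if $H_k(G;\cN G)=0$ for all $k\ge0$, where $\cN G$ is the group von Neumann algebra. Suppose that $G$ is of type $F$, that is, the fundamental group of a finite aspherical complex $X$. Then invisibility means that the Laplacian on the $\ell^2$-cochains of $\widetilde X$ has a bounded inverse in every degree. This is much stronger than the vanishing of all $\ell^2$-Betti numbers.

Gromov's zero-in-the-spectrum conjecture \cite{Gr} says that the fundamental group of a closed aspherical manifold is never $\ell^2$-invisible. It follows from the strong Novikov conjecture \cite[Theorem 12.7]{Lu}. L\"uck asked whether a finiteness condition alone forces the same conclusion \cite[Remark 12.4]{Lu}: is there an $\ell^2$-invisible group of type $F$, or at least of type $F_\infty$?

\subsection*{Previous results}
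The known examples give up either asphericity or finiteness. Farber and Weinberger \cite{FW} constructed a finite $3$-complex, and closed manifolds of every dimension at least $6$, whose universal covers do not have zero in the spectrum. Higson, Roe and Schick \cite{HRS} extended the construction to other fundamental groups. These constructions do not produce aspherical spaces.

Oguni \cite{Og} found finitely presented $\ell^2$-invisible groups. Sauer and Thumann \cite{ST} found examples of type $F_\infty$, including Thompson's group $V$. Thumann \cite{Th} extended this to a large class of operad groups, and Wu, Wu, Zhao and Zhou \cite{WWZZ} to labeled Thompson groups. These Thompson-like groups contain direct products of arbitrarily many non-amenable groups, and they have infinite cohomological dimension.

The type $F$ question remained open. It is described as a major open problem in \cite{WWZZ}, and it was recently posed again by Bader, Glasner, Gorfine and Sauer \cite[Question 4.19]{BGGS}.

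\subsection*{New results}
We answer this question and determine the least possible dimension of an example.

\begin{mainthm}\label{A}
There is a finite connected nonpositively curved cube complex $X$ of dimension $3$ such that the Laplacian on the $\ell^2$-cochains of $\widetilde X$ is invertible in every degree. In particular $\Gamma=\pi_1(X)$ is of type $F$, and
\[
H_k(\Gamma;\cN\Gamma)=H_k(\Gamma;C^*_r\Gamma)=H_k(\Gamma;\ell^2\Gamma)=H^k(\Gamma;\ell^2\Gamma)=0\qquad\text{for all }k\ge 0 .
\]
\end{mainthm}

\begin{mainthm}\label{B}
\begin{enumerate}
\item[(a)] If $K$ is a finite connected complex of dimension at most $2$, then zero is in the spectrum of the Laplacian of $\widetilde K$ in some degree.
\item[(b)] No finitely presented group of cohomological dimension at most $2$ is $\ell^2$-invisible.
\item[(c)] If $M$ is a closed connected Riemannian $4$-manifold that is not aspherical, then zero is in the spectrum of the Laplacian of $\widetilde M$ in some degree.
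\end{enumerate}
\end{mainthm}

Part (a) proves the conjecture in \cite[\S5.2]{Lo}, which Lott showed to be equivalent to it. Part (c) reduces his question for closed $4$-manifolds \cite[\S5.3]{Lo} to Gromov's conjecture in dimension $4$.

The Laplacian of a product is $\Delta\otimes1+1\otimes\Delta$. Hence $\Gamma\times G$ is $\ell^2$-invisible for every group $G$ of type $F$, and the groups $\Gamma\times\Z^{d-3}$ give examples in each dimension $d\ge3$. A regular neighbourhood of $X$ in $\R^7$ is a compact aspherical manifold \emph{with boundary} whose $\ell^2$-cohomology vanishes. We do not settle Gromov's conjecture for closed manifolds.

\subsection*{Outline}
The complex $X$ consists of a product of two graphs with finitely many cylinders attached. The cross-section of each cylinder is again a product of two graphs. These products have $\ell^2$-cohomology only in degree $2$, where it has explicit coordinates (Section~\ref{s:fans}). By Mayer--Vietoris, Theorem~\ref{A} becomes the unique solvability of one finite system of linear equations over $\ell^2\Gamma$.

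The attaching maps enter this system through tensors $\alpha\otimes\alpha'$, where $\alpha,\alpha'$ are roots of type $A_n$. An integer vector has integer coordinates in any basis consisting of roots. For tensor products of roots this fails badly: we find a basis in which prescribed integer tensors have very small coordinates (Section~\ref{s:tensors}). We use this basis to attach the cylinders so that the system is block triangular (Section~\ref{s:complex}). One diagonal block is unitary. The other is inverted by a Neumann series (Section~\ref{s:proof}).

Products of free groups were also the starting point of Farber and Weinberger. The estimate for the Neumann series is a variant of Haagerup's inequality \cite{Ha} for words of length one. Theorem~\ref{B} is proved independently in Section~\ref{s:two}.

\section{Conventions}

All (co)homology is unreduced: we never take closures of images. For a finite connected CW complex $K$ with fundamental group $G$, the complex $C^*(K;\ell^2G)$ consists of the square-summable cellular cochains on $\widetilde K$. Its Laplacians are $\Delta_k=\delta\delta^*+\delta^*\delta$. The following is standard; compare \cite[Lemma 12.3]{Lu}.

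\begin{lem}\label{l:equiv}
The following are equivalent:
\begin{enumerate}
\item[(i)] $H^*(K;\ell^2G)=0$;
\item[(ii)] every $\Delta_k$ is invertible;
\item[(iii)] the complex $C^*_rG\otimes_{\Z G}C_*(\widetilde K)$ is contractible;
\item[(iv)] $H_*(K;\cN G)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Under (i) all coboundary maps have closed image and there are no nonzero harmonic cochains, which gives (ii). Under (ii), each $\Delta_k^{-1}$ is a matrix over $C^*_rG$, and $\partial^*\Delta^{-1}$ is a contraction. Clearly (iii) implies (iv). Under (iv), $\cN G\otimes_{\Z G}C_*(\widetilde K)$ is an acyclic complex of free modules which is bounded below, so it is contractible. Applying $\operatorname{Hom}_{\cN G}(-,\ell^2G)$ gives (i).
\end{proof}

Condition (iii) implies that homology vanishes with coefficients in any $C^*_rG$-module. The last step of the proof, applied to a free resolution of $\Z$, shows that $H^*(G;\ell^2G)=0$ for every $\ell^2$-invisible group $G$. If $K$ triangulates a closed Riemannian manifold, the four conditions are also equivalent to invertibility of the Laplacian on $L^2$-forms on $\widetilde K$ in all degrees; see \cite{Lo} and \cite[Chapter 12]{Lu}.

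We call a unitary local system on a connected complex \emph{regular} if its monodromy is a multiple of the regular representation. The pullback of a regular local system along a $\pi_1$-injective map is regular.

\section{A basis of elementary tensors}\label{s:tensors}

Let $e_1,\dots,e_n$ be the standard basis of $\R^n$, with $n\ge6$, and put $e_0=0$. A \emph{root} is a vector $e_i-e_j$ with $0\le i,j\le n$ and $i\ne j$. An \emph{elementary tensor} is a tensor product of two roots. We view tensors as matrices. The matrix units $E_{ij}=e_i\otimes e_j$, for $i,j\geq1$, are elementary. Put
\[
\beta_1=e_2-e_3,\quad \mu_1=2e_1-e_2-e_3,\quad \beta_2=e_5-e_6,\quad \mu_2=2e_4-e_5-e_6 .
\]
The sixteen tensor products of two of these vectors are linearly independent. Let
\[
\cQ=\{\beta_1\otimes\beta_1,\ \beta_1\otimes\beta_2,\ \beta_2\otimes\beta_1\},
\]
and let $\cS$ consist of the other thirteen. Thus $\cS$ contains $\beta_2\otimes\beta_2$ and all products with a factor $\mu_1$ or $\mu_2$.

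\begin{lem}\label{l:basis}
For every integer $D\ge1$ there are $n\ge6$ and elementary tensors $\rho_1,\dots,\rho_{n^2-3}$ with the following properties.
\begin{enumerate}
\item[(a)] Together with $\cQ$ they form a basis of $\R^n\otimes\R^n$.
\item[(b)] Every $v\in\cS$ can be written as $v=\sum_k\lambda_{v,k}\rho_k$, where at most $66D$ coefficients are nonzero and each of these is $\pm1/D$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $v\in\cS$ is an integer $6\times6$ matrix. Its entries sum to zero, and their absolute values sum to at most $16$. We can therefore write
\[
Dv=\sum_{m=1}^{M}(-1)^{m-1}E_{i_mj_m},\qquad 1\le i_m,j_m\le6,
\]
with $M\le16D$ even. Choose distinct indices $a_0,\dots,a_M>6$, using disjoint sets of indices for different $v$. Let $n$ be the largest index used.

We form a list $\mathcal L_v$ of $4M+2\le 66D$ elementary tensors. It begins with $E_{a_0a_0}$. Next, for $m=1,\dots,M$ in turn, with $(i,j,a,b)=(i_m,j_m,a_{m-1},a_m)$, it contains
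\begin{equation}\label{e:four}
(e_i-e_b)\otimes e_j,\quad e_b\otimes(e_j-e_a),\quad (-e_a)\otimes e_b,\quad (e_b-e_a)\otimes(e_a-e_b).
\end{equation}
It ends with $E_{a_Ma_M}$. The four tensors \eqref{e:four} add up to $E_{ij}-E_{aa}-E_{bb}$. The alternating sum of these expressions over $m$ is $Dv-E_{a_0a_0}+E_{a_Ma_M}$. Hence
\begin{equation}\label{e:signed}
Dv=\sum_{\rho\in\mathcal L_v}\pm\rho .
\end{equation}

Every member of $\mathcal L_v$ except the last has a nonzero entry at a position outside the $6\times6$ corner where all earlier members, and all members of the other lists, vanish. The position is $(a_0,a_0)$ for the first member. For the tensors \eqref{e:four} the positions are $(b,j)$, $(b,a)$, $(a,b)$ and $(b,b)$, respectively. So the lists without their last members, together with $\cQ\cup\cS$, form a linearly independent family.

By \eqref{e:signed}, replacing each $v\in\cS$ in this family by the last member of $\mathcal L_v$ does not change the span. Thus the full lists together with $\cQ$ are linearly independent. Complete them to a basis by adding matrix units. This gives (a), and \eqref{e:signed} gives (b).
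\end{proof}

\section{The cohomology of a product of two graphs}\label{s:fans}

A \emph{fan} is a finite connected graph $R$ with a base vertex $*$ in which every edge joins $*$ to another vertex. The other vertices are called \emph{tips}. We require a distinguished tip, labelled $0$, which meets exactly three edges $d_1,d_2,d_3$.

For a tip $p$, let $L_p$ be the space of real linear combinations of the edges ending at $p$ whose coefficients sum to zero. Put $L(R)=\bigoplus_pL_p$. The space $L_0$ has the basis
\[
\beta=d_2-d_3,\qquad \mu=2d_1-d_2-d_3 .
\]

Let $\cW$ be a regular local system on $R$. For an edge $d$ ending at $p$, let $\tau(d)\colon\cW_*\to\cW_p$ be parallel transport. Extend $\tau$ linearly to $L_p$.

\begin{lem}\label{l:kesten}
The operator $\tau(\mu)$ is invertible, and $\|\tau(\mu)^{-1}\|\le4$.
\end{lem}

\begin{proof}
We have $\tau(\mu)=\tau(d_1)(2-a-b)$, where $a=\tau(d_1)^{-1}\tau(d_2)$ and $b=\tau(d_1)^{-1}\tau(d_3)$. These are the generators of a free group of rank two, acting by a multiple of its regular representation. By Kesten's theorem \cite{Ke}, $\|a+a^*+b+b^*\|=2\sqrt3$. So the real part of $2-a-b$ is at least $2-\sqrt3>1/4$.
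\end{proof}

For $x\in L_p$ put $\sigma(x)=\tau(x)\tau(\mu)^{-1}\colon \cW_0\to\cW_p$. Then
\begin{equation}\label{e:eight}
\|\sigma(x)\|\le8\quad\text{if $x$ is the difference of two edges.}
\end{equation}

Now let $R,R'$ be fans and let $\cV$ be a regular local system on $R\times R'$. Primes refer to the second factor. A \emph{form} is a family $c$ of $\R$-linear maps $L_p\otimes L'_q\to\cV_{(p,q)}$, one for each pair of tips. It is \emph{normal} if it vanishes on all tensors $\mu\otimes x'$ and $x\otimes\mu$.

We record the value of a cellular $2$-cochain on a square $d\times d'$ in the fibre over the corner $(p,q)$, where $p$ and $q$ are the tips of $d$ and $d'$. By linear extension and restriction, each $2$-cochain then determines a form, denoted by the same letter. Every form arises this way.

\begin{lem}\label{l:product}
We have $H^k(R\times R';\cV)=0$ for $k\ne2$. The group $H^2(R\times R';\cV)$ is isomorphic to the space of normal forms by $[c]\mapsto\bar c$, where
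\begin{equation}\label{e:normal}
\begin{split}
\bar c(x\otimes x')={}&c(x\otimes x')-\sigma(x)\,c(\mu\otimes x')\\
&-\sigma'(x')\,c(x\otimes\mu)+\sigma'(x')\sigma(x)\,c(\mu\otimes\mu).
\end{split}
\end{equation}
Here $\sigma$ and $\sigma'$ are formed in the appropriate horizontal and vertical copies of $R$ and $R'$.
\end{lem}

\begin{proof}
First consider one fan $R$ with a regular local system $\cW$. Record the value of a $1$-cochain on an edge in the fibre over its tip. For a $0$-cochain $w$ and an edge $d$ ending at $p$, we have $(\delta w)(d)=w_p-\tau(d)w_*$. Hence $(\delta w)(x)=-\tau(x)w_*$ for $x\in L_p$.

Let $F(\cW)$ be the space of families of linear maps $L_p\to\cW_p$ that vanish on $\mu$. We claim that
\begin{equation}\label{e:exact}
0\longrightarrow C^0(R;\cW)\xrightarrow{\ \delta\ }C^1(R;\cW)\xrightarrow{\ \nu\ }F(\cW)\longrightarrow0
\end{equation}
is exact, where $(\nu c)(x)=c(x)-\sigma(x)c(\mu)$. Clearly $\nu\delta=0$ and $\nu$ is onto. If $\delta w=0$, then $\tau(\mu)w_*=0$, so $w_*=0$ and then $w=0$. If $\nu c=0$, put $w_*=-\tau(\mu)^{-1}c(\mu)$. The function $d\mapsto c(d)+\tau(d)w_*$ vanishes on each $L_p$, so it has a constant value $w_p$ on the edges ending at $p$. Thus $c=\delta w$. This proves the claim.

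The cochain complex of $R\times R'$ is the total complex of a double complex. The sequence \eqref{e:exact} is natural in $\cW$, so we may apply it to all rows. It follows that $\nu$ induces isomorphisms
\[
H^k(R\times R';\cV)\cong H^{k-1}(R';\cW'),
\]
where $\cW'$ has fibre $F(\cV|_{R\times\{y\}})$ over $y$. The local system $\cW'$ is a finite direct sum of systems of the form $\cV|_{\{p\}\times R'}$, so it is regular. Now apply \eqref{e:exact} to $R'$ and $\cW'$. The composite of the two maps $\nu$ is \eqref{e:normal}.
\end{proof}

\section{The complex}\label{s:complex}

Fix $D=10^8$. Take $n$ and $\rho_k=\alpha_k\otimes\alpha_k'$ from Lemma~\ref{l:basis}, where $\alpha_k,\alpha_k'$ are roots. Put $N=n^2-2$. Thus $k$ runs from $1$ to $N-1$, and $n\le N$.

\subsection*{Three fans}
\begin{itemize}
\item The fan $\Theta$ has only the tip $0$.
\item The fan $\Sigma$ has further tips $1,\dots,N$, each meeting two edges. Let $z_p\in L_p$ be the difference of these two edges. In both $\Theta$ and $\Sigma$ put $z_0=\beta$.
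\item The fan $Y$ has further tips $1,\dots,N$. Its tip $p\geq 1$ meets $n+1$ edges $d^p_0,\dots,d^p_n$.
\end{itemize}
For $1\le p\le N$, identify $\R^n$ with the space $L_p$ of $Y$ by $e_i\mapsto d_i^p-d_0^p$. Write $x^p\in L_p$ for the image of $x\in\R^n$, and $v^{pq}\in L_p\otimes L_q$ for the image of $v\in\R^n\otimes\R^n$. Roots correspond to differences of two edges. Put
\[
U=L(Y)/\R\mu=\R\beta\oplus L_1\oplus\dots\oplus L_N .
\]

\subsection*{Maps of fans}
The following graph maps preserve $*$, send tips to tips, and are injective on edges. In particular they are immersions.
\begin{itemize}
\item The map $f_0\colon\Theta\to Y$ is the inclusion of the edges $d_1,d_2,d_3$.
\item For a root $\alpha$, the map $f_\alpha\colon\Sigma\to Y$ equals $f_0$ on $\Theta$. For $p\ge1$ it maps the two edges at $p$ so that $z_p\mapsto\alpha^p$.
\item For $1\le k\le N$ and $i\in\{1,2\}$, the map $h_{k,i}\colon\Theta\to Y$ sends $d_1,d_2,d_3$ to $d^k_{3i-2},d^k_{3i-1},d^k_{3i}$. Thus $\beta\mapsto\beta_i^k$ and $\mu\mapsto\mu_i^k$.
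\item For $1\le k\le N$, the map $g_k\colon\Sigma\to Y$ equals $h_{k,1}$ on $\Theta$. For $p\ge1$ it maps the two edges at $p$ to $d^p_5,d^p_6$, so that $z_p\mapsto\beta_2^p$.
\end{itemize}

\subsection*{The cylinders}
We obtain $X$ from $Y\times Y$ by attaching finitely many cylinders $Z_j\times[0,1]$. The end $Z_j\times\{0\}$ is attached by a map $\varphi_j\times\varphi_j'$, and the end $Z_j\times\{1\}$ by a map $\psi_j\times\psi_j'$, according to this table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
\text{type}&\text{indexed by}&Z_j&\varphi_j\times\varphi_j'&\psi_j\times\psi_j'\\\hline
\mathrm{I}&1\le k\le N-1&\Sigma\times\Sigma&f_{\alpha_k}\times f_{\alpha_k'}&g_k\times g_k\\
\mathrm{II}&1\le i\le n&\Theta\times\Sigma&f_0\times f_{e_i}&h_{i,2}\times g_N\\
\mathrm{III}&1\le i\le n&\Sigma\times\Theta&f_{e_i}\times f_0&g_N\times h_{i,2}\\
\mathrm{IV}&\text{(one cylinder)}&\Theta\times\Theta&f_0\times f_0&h_{1,2}\times h_{1,2}\\
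\mathrm{V}&\beta_i^p\otimes\beta_{i'}^q\in\Omega&\Theta\times\Theta&f_0\times f_0&h_{p,i}\times h_{q,i'}
\end{array}
\]
Here $\Omega$ is the set of tensors $v^{pq}$, with $v\in\cQ$ and $1\le p,q\le N$, that do \emph{not} occur in the list
\begin{equation}\label{e:list}
\begin{gathered}
\beta_1^k\otimes\beta_1^k,\quad \beta_1^k\otimes\beta_2^q,\quad \beta_2^p\otimes\beta_1^k\qquad(1\le k\le N-1,\ 1\le p,q\le N),\\
\beta_2^i\otimes\beta_1^N,\quad \beta_1^N\otimes\beta_2^i\qquad(1\le i\le n).
\end{gathered}
\end{equation}
The five families in this list are disjoint. We use $j=k$ as the label of the $k$th cylinder of type I.

\begin{lem}\label{l:npc}
The space $X$ is a finite connected nonpositively curved cube complex of dimension $3$. In particular it is aspherical.
\end{lem}

\begin{proof}
All vertices of $X$ lie in $Y\times Y$, whose vertex links are complete bipartite graphs. A product of two graph immersions embeds each vertex link as a full subgraph. So each vertex link of $X$ is obtained from a complete bipartite graph by attaching cones, with distinct apexes, along full subgraphs. Such a complex is flag. Gromov's link criterion and the Cartan--Hadamard theorem now apply \cite[Chapters II.4 and II.5]{BH}.
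\end{proof}

The attaching maps preserve the base point $(*,*)$ and are $\pi_1$-injective. Hence $\Gamma=\pi_1(X)$ is a multiple HNN extension of $A=\pi_1(Y\times Y)$, with one stable letter $t_j$ for each cylinder. The groups $A$ and $\pi_1(Z_j)$ inject into $\Gamma$.

\subsection*{Slots}
A \emph{slot} is a triple $s=(j,p,q)$, where $p$ and $q$ are tips of the first and second factors of $Z_j$. Each slot will give one linear equation. Its two ends give the tensors
\[
l_s=\varphi_j(z_p)\otimes\varphi_j'(z_q),\qquad r_s=\psi_j(z_p)\otimes\psi_j'(z_q)
\]
in $U\otimes U$. We also need
\[
r_{s,1}=\psi_j(\mu)\otimes\psi_j'(z_q),\quad r_{s,2}=\psi_j(z_p)\otimes\psi_j'(\mu),\quad r_{s,3}=\psi_j(\mu)\otimes\psi_j'(\mu).
\]
Call a tensor \emph{small} if it equals $v^{pq}$ for some $v\in\cS$ and $1\le p,q\le N$. Call a slot $s$ \emph{forward} if $r_s$ is small, and \emph{backward} otherwise.

\begin{lem}\label{l:slots}
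\begin{enumerate}
\item[(a)] The tensors $r_{s,1},r_{s,2},r_{s,3}$ are small for every slot $s$.
\item[(b)] The $l_s$ for $s$ forward, together with the $r_s$ for $s$ backward, form a basis of $U\otimes U$ indexed by the slots.
\item[(c)] The span $P$ of the $l_s$ for $s$ forward contains all small tensors. It also contains $l_s$ for every backward slot $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Each map $g_k$ or $h_{k,i}$ sends $\mu$ to a copy of $\mu_1$ or $\mu_2$, and sends every $z_p$ to a copy of $\beta_1$ or $\beta_2$. This gives (a). It also shows that $s$ is forward exactly when $r_s$ is a copy of $\beta_2\otimes\beta_2$. The forward slots are therefore the following.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
\text{type}&\mathrm{I}&\mathrm{II}&\mathrm{III}&\mathrm{IV}\\\hline
\text{tips}&p,q\ge1&p=0,\ q\ge1&p\ge1,\ q=0&p=q=0\\
l_s&\rho_k^{pq}&\beta\otimes e_i^q&e_i^p\otimes\beta&\beta\otimes\beta
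\end{array}
\]
The tensors in the last three columns form a basis of $\beta\otimes U+U\otimes\beta$.

As $s$ runs over the backward slots of types I, II and III, the tensor $r_s$ runs through \eqref{e:list} without repetition. Each cylinder of type V has one slot, and its $r_s$ is the corresponding element of $\Omega$. So the backward slots give each $v^{pq}$ with $v\in\cQ$ exactly once. By Lemma~\ref{l:basis}(a), these tensors and the $\rho_k^{pq}$ form a basis of $\bigoplus_{p,q\ge1}L_p\otimes L_q$. This proves (b).

By Lemma~\ref{l:basis}(b),
\begin{equation}\label{e:small}
v^{pq}=\sum_{k=1}^{N-1}\lambda_{v,k}\,l_{(k,p,q)}\qquad(v\in\cS,\ 1\le p,q\le N),
\end{equation}
so small tensors lie in $P$. Finally, a backward slot has $p=0$ or $q=0$. Its tensor $l_s$ thus lies in $\beta\otimes U+U\otimes\beta\subset P$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:proof}

Let $V=\ell^2\Gamma$ be the left regular representation, and let $\cV$ be the associated local system on $X$. By Lemmas~\ref{l:equiv} and~\ref{l:npc}, it suffices to show that $H^*(X;\cV)=0$.

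The pullbacks of $\cV$ to $Y\times Y$ and to the $Z_j$ are regular. By Lemma~\ref{l:product}, their cohomology is concentrated in degree $2$. The Mayer--Vietoris sequence shows that $H^0(X;\cV)=H^1(X;\cV)=0$, and it gives an exact sequence
\[
0\to H^2(X;\cV)\to H^2(Y\times Y;\cV)\xrightarrow{\ \Phi\ }\bigoplus_jH^2(Z_j;\cV)\to H^3(X;\cV)\to0 .
\]
The $j$th component of $\Phi$ is the difference of the pullbacks to the two ends of the $j$th cylinder, compared by parallel transport along $[0,1]$. We show that $\Phi$ is bijective.

\subsection*{Step 1: a formula for $\Phi$}
Identify the fibre over each vertex of $Y\times Y$ with $V$, using a path in $Y\times Y$ to the base point. Transport along any edge path in $Y\times Y$ is then given by an element of $A$. Orient the stable letters so that $t_j$ is transport along $\{(*,*)\}\times[0,1]$ from level $1$ to level $0$. For a slot $s=(j,p,q)$, transport along $\{(p,q)\}\times[0,1]$ in the same direction is then given by an element
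\[
u_s\in At_jA .
\]
Let $\cA$ be the $C^*$-algebra of operators on $V$ generated by $A$.

By Lemma~\ref{l:product}, $H^2(Y\times Y;\cV)$ is the space of $\R$-linear maps $c\colon U\otimes U\to V$. A normal form on $Z_j$ is specified by arbitrary values on the tensors $z_p\otimes z_q$. So the target of $\Phi$ is a sum of copies of $V$, one for each slot.

The maps $\varphi_j,\varphi_j'$ send $\mu$ to $\mu$. Hence the pullback of $c$ to level $0$ is already normal, and its value on $z_p\otimes z_q$ is $c(l_s)$. The pullback to level $1$ has to be normalized by \eqref{e:normal}. We obtain
\begin{equation}\label{e:Phi}
(\Phi c)_s=c(l_s)-u_s\Bigl(c(r_s)+\sum_{i=1}^3a_{s,i}\,c(r_{s,i})\Bigr).
\end{equation}
The operators $a_{s,i}$ are the coefficients in \eqref{e:normal}. They are built from transports inside $Y\times Y$ by sums, products and inverses, so they lie in $\cA$. By \eqref{e:eight},
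\begin{equation}\label{e:81}
1+\sum_{i=1}^3\|a_{s,i}\|\le1+8+8+64=81 .
\end{equation}

\subsection*{Step 2: $\Phi$ is block triangular}
By Lemma~\ref{l:slots}(b), we may use
\[
x=\bigl(c(l_s)\bigr)_{s\text{ forward}},\qquad x'=\bigl(c(r_s)\bigr)_{s\text{ backward}}
\]
as free coordinates for $c$. Let $\mathcal H$ be the sum of copies of $V$ indexed by the small tensors. By \eqref{e:small}, the values of $c$ on the small tensors form the vector $\Lambda x\in\mathcal H$, where
\begin{equation}\label{e:Lambda}
(\Lambda x)(v^{pq})=\sum_{k=1}^{N-1}\lambda_{v,k}\,x_{(k,p,q)} .
\end{equation}
For $y\in\mathcal H$ and a forward slot $s$, put
\begin{equation}\label{e:B}
(By)_s=u_s\Bigl(y(r_s)+\sum_{i=1}^3a_{s,i}\,y(r_{s,i})\Bigr).
\end{equation}
This makes sense because all four tensors on the right are small.

By \eqref{e:Phi}, the forward components of $\Phi c$ are those of $(1-B\Lambda)x$. For a backward slot $s$, the tensors $l_s$ and $r_{s,i}$ lie in $P$ by Lemma~\ref{l:slots}. So $(\Phi c)_s$ is the sum of $-u_sx'_s$ and a term depending only on $x$. Therefore
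\[
\Phi=\begin{pmatrix}1-B\Lambda&0\\ *&-\operatorname{diag}(u_s)\end{pmatrix}.
\]
The lower right block is unitary. If $1-\Lambda B$ is invertible on $\mathcal H$, then $1-B\Lambda$ has the inverse $1+B(1-\Lambda B)^{-1}\Lambda$. It thus remains to invert $1-\Lambda B$.

\subsection*{Step 3: $\Lambda B$ is a contraction in an equivalent norm}
Each $\gamma\in\Gamma$ has a reduced expression $b_0t_{j_1}^{\epsilon_1}b_1\cdots t_{j_m}^{\epsilon_m}b_m$ in the HNN extension, with $b_i\in A$ and $\epsilon_i=\pm1$. The string $w(\gamma)=t_{j_1}^{\epsilon_1}\cdots t_{j_m}^{\epsilon_m}$ depends only on $\gamma$: it lists the edge labels along the geodesic from $A$ to $\gamma A$ in the Bass--Serre tree \cite{Se}. Strings are formal sequences of letters, and we concatenate them without cancellation.

Let $\pr_w$ be the orthogonal projection of $V$ onto $\ell^2\{\gamma:w(\gamma)=w\}$. These projections are mutually orthogonal and sum to the identity. Left multiplication by $A$ does not change $w(\gamma)$, so they commute with $\cA$. Left multiplication by $u\in At_kA$ either adds an initial letter $t_k$ to $w(\gamma)$ or deletes an initial letter $t_k^{-1}$. Hence, for $\xi\in V$,
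\begin{equation}\label{e:shift}
\|\pr_wu\xi\|\le\|\pr_{t_k^{-1}w}\xi\|+
\begin{cases}\|\pr_{w'}\xi\|&\text{if }w=t_kw',\\0&\text{if $w$ does not begin with $t_k$.}\end{cases}
\end{equation}

For $y\in\mathcal H$ define
\[
m_w(y)=\max_{r\text{ small}}\|\pr_wy(r)\|,\qquad \tn y=\Bigl(\sum_wm_w(y)^2\Bigr)^{1/2}.
\]
There are finitely many small tensors, so $\tn\cdot$ is equivalent to the Hilbert norm on $\mathcal H$.

Put $\kappa_k=\max_{v\in\cS}|\lambda_{v,k}|$. By Lemma~\ref{l:basis}(b),
\[
\|\kappa\|_2^2\le 13\cdot 66D\cdot D^{-2}=858/D .
\]
In \eqref{e:Lambda}, each cylinder of type I contributes exactly one slot. Combining this with \eqref{e:B}, \eqref{e:81} and \eqref{e:shift} gives
\[
m_w(\Lambda By)\le81\,(S_w+T_w),
\]
where
\[
S_w=\sum_{k=1}^{N-1}\kappa_k\,m_{t_k^{-1}w}(y),\qquad
T_w=\begin{cases}\kappa_k\,m_{w'}(y)&\text{if }w=t_kw',\ 1\le k\le N-1,\\0&\text{otherwise.}\end{cases}
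\]
The map $(k,w)\mapsto t_k^{-1}w$ is injective. By Cauchy--Schwarz,
\[
\sum_wS_w^2\le\|\kappa\|_2^2\sum_{w,k}m_{t_k^{-1}w}(y)^2\le\|\kappa\|_2^2\,\tn y^2 .
\]
Also
\[
\sum_wT_w^2=\sum_{k,w'}\kappa_k^2\,m_{w'}(y)^2=\|\kappa\|_2^2\,\tn y^2 .
\]
Since $D=10^8$, we conclude that
\[
\tn{\Lambda By}\le162\sqrt{858/D}\;\tn y\le\tfrac12\tn y .
\]
So $1-\Lambda B$ is invertible by the Neumann series. Hence $\Phi$ is bijective, and Theorem~\ref{A} is proved. \qed

\section{Proof of Theorem \ref{B}}\label{s:two}

The construction depended on the fractional coefficients in Lemma~\ref{l:basis}. One dimension lower there is an integrality obstruction.

\begin{prop}\label{p:inj}
Let $K$ be a finite connected CW complex with infinite fundamental group $G$. If $H^1(K;\ell^2G)=0$, then the natural map
\[
H^k(K;\Z G)\longrightarrow H^k(K;\ell^2G)
\]
is injective for $k=0,1,2$.
\end{prop}

\begin{proof}
The complex $C^*(K;\Z G)$ consists of the finitely supported integer cochains on $\widetilde K$. These are exactly the square-summable integer cochains. The case $k=0$ is trivial. For $k=1,2$, let $z$ be such a $k$-cochain, and suppose that $z=\delta\omega$ with $\omega$ square-summable. Taking real parts, we may assume that $\omega$ is real.

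If $k=1$, the function $\omega$ is constant modulo $\Z$. It tends to zero on the infinite vertex set of $\widetilde K$, so it is integer valued, as required.

Let $k=2$. Modulo $\Z$, the cochain $\omega$ is a $1$-cocycle. Since $\widetilde K$ is simply connected, there is a function $\theta$ from its vertices to $\R/\Z$ with $\delta\theta\equiv\omega$. Consider the complex valued function $\phi=e^{2\pi i\theta}$. On each edge we have $|\delta\phi|\le2\pi|\omega|$, so $\delta\phi$ is a square-summable cocycle.

By hypothesis, $\phi-\zeta$ is square-summable for some constant $\zeta$. Since $|\phi|=1$ and there are infinitely many vertices, $|\zeta|=1$. After adding a constant to $\theta$, we may assume that $\zeta=1$.

Let $\tilde\theta$ be the lift of $\theta$ with values in $(-\frac12,\frac12]$. Then $4|\tilde\theta|\le|\phi-1|$, so $\tilde\theta$ is square-summable. The cochain $\omega-\delta\tilde\theta$ is therefore square-summable and integer valued. So it is finitely supported, and its coboundary is $z$.
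\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In each part let $G$ be the group or fundamental group in question, and suppose that the conclusion fails. By Lemma~\ref{l:equiv} and the comments after it, cohomology with coefficients in $\ell^2G$ vanishes in all degrees. Vanishing in degree $0$ shows that $G$ is infinite.

(a) By Proposition~\ref{p:inj}, $C^*(K;\Z G)$ is acyclic. It is a bounded complex of finitely generated free modules, so it is contractible. Its dual $C_*(\widetilde K)$ is then contractible too. This contradicts $H_0(\widetilde K)=\Z$.

(b) Let $K$ be a finite presentation complex of $G$. For any coefficient module, the natural map $H^k(G;-)\to H^k(K;-)$ is bijective for $k\le1$ and injective for $k=2$. By Proposition~\ref{p:inj}, $H^k(G;\Z G)$ injects into $H^k(G;\ell^2G)=0$ for $k\le2$. But a finitely presented group of cohomological dimension $d\le2$ is of type $FP$, and so $H^d(G;\Z G)\ne0$ by \cite[Proposition VIII.6.7]{Br}.

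(c) Poincar\'e duality on $\widetilde M$ and Proposition~\ref{p:inj} give
\[
H_{4-k}(\widetilde M;\Z)\cong H^k_c(\widetilde M;\Z)=H^k(M;\Z G)=0\qquad(k=0,1,2).
\]
Since $\widetilde M$ is simply connected, it is contractible. This contradicts the assumption that $M$ is not aspherical.
\end{proof}

In particular, the group $\Gamma$ of Theorem~\ref{A} has cohomological dimension exactly $3$. An $\ell^2$-invisible group of type $F$ and cohomological dimension $d$ therefore exists if and only if $d\ge3$.

\end{document}
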